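\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\car}{c_{\mathrm{area}}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Tors}{Tors}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\sys}{sys}
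\DeclareMathOperator{\dft}{def}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Volume, torsion and Lyapunov exponents]{Volume and torsion of pseudo-Anosov mapping tori, and the Lyapunov spectrum of square-tiled surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that the first term of the Eskin--Kontsevich--Zorich formula for the sum of the Lyapunov exponents of the Kontsevich--Zorich cocycle is a hyperbolic volume. Suppose that the periodic orbits of a sequence of pseudo-Anosov maps equidistribute towards an $\SL_2(\R)$-invariant measure on a stratum of quadratic differentials with zeros of orders $d_i$. Then the volume of the mapping torus divided by the entropy tends to $\frac{\pi}{4}\sum d_i(d_i+4)/(d_i+2)$. For a typical pseudo-Anosov map in genus $g$ the limit is $5\pi(g-1)/3$. We also compute the typical ratio of the logarithm of the torsion in homology to the volume. Using covers of a square-tiled surface, we construct closed hyperbolic $3$-manifolds whose injectivity radii tend to infinity and for which this ratio tends to $1/6\pi$, the constant in the torsion growth conjectures of Bergeron--Venkatesh and L\"uck.
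\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The KZ cocycle and mapping tori}

Let $S$ be a closed oriented surface of genus $g\ge2$. The Kontsevich--Zorich (KZ) cocycle transports $H^1(S,\R)$ along the orbits of the Teichm\"uller flow. Given an ergodic $\SL_2(\R)$-invariant probability measure $\nu$ on a stratum of abelian or holomorphic quadratic differentials, we write $\lambda_1\ge\dots\ge\lambda_g\ge0$ for its nonnegative Lyapunov exponents. For the Masur--Veech measures of abelian strata, these exponents are positive by G.~Forni \cite{Fo} and distinct by A.~Avila and M.~Viana \cite{AV}. For square-tiled surfaces (origamis), C.~Matheus, M.~M\"oller and J.-C.~Yoccoz \cite{MMY} showed that simplicity can be detected from the action on homology of a few affine homeomorphisms.

The main general information about the values of the exponents is the formula of A.~Eskin, M.~Kontsevich and A.~Zorich \cite{EKZ}. For strata and for closed $\SL_2(\R)$-orbits it reads
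\begin{equation}\label{e.EKZ}
\Lambda:=\lambda_1+\dots+\lambda_g=\kappa+\frac{\pi^2}{3}\,\car,
\qquad
\kappa:=\frac1{24}\sum_i\frac{d_i(d_i+4)}{d_i+2}.
\end{equation}
Here $\car\ge0$ is the area Siegel--Veech constant of $\nu$, and the $d_i$ are the orders of the zeros of the quadratic differentials. An abelian differential $\omega$ is counted as $\omega^2$, so that a zero of $\omega$ of order $m$ contributes $m(m+2)/12(m+1)$ to $\kappa$.

A periodic orbit of the Teichm\"uller flow comes from a pseudo-Anosov map $\phi$. Its period $\ell(\phi)$ is the logarithm of the stretch factor, that is, the entropy of $\phi$. By Thurston's theorem, the mapping torus $M_\phi$ is a closed hyperbolic $3$-manifold. Its first homology is $\Z\oplus\coker(\phi_*-1)$, so one expects $\Lambda$ to measure the size of the torsion subgroup $\Tors H_1(M_\phi)$. The purpose of this paper is to show that $\kappa$ measures the volume of $M_\phi$.

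The known relations between volume and entropy are inequalities. J.~Brock \cite{Br2} compared $\Vol(M_\phi)$ with the Weil--Petersson translation length. S.~Kojima and G.~McShane \cite{KM} proved that
\begin{equation}\label{e.KM}
\Vol(M_\phi)\le 6\pi(g-1)\,\ell(\phi);
\end{equation}
see also \cite{BB}. There is no linear lower bound. For random walks on the mapping class group, G.~Viaggi \cite{Vi} proved a law of large numbers for the volume, with a limit that is not explicit. Exponential growth of torsion for random $3$-manifolds is proved in \cite{Baik}.

Torsion and volume are expected to be related in a precise way. N.~Bergeron and A.~Venkatesh \cite{BV} (for congruence covers of arithmetic manifolds) and W.~L\"uck \cite{Lu} conjecture that
\begin{equation}\label{e.BV}
\frac{\log|\Tors H_1(M_j)|}{\Vol(M_j)}\longrightarrow\frac1{6\pi}
\end{equation}
along suitable towers of covers of a closed hyperbolic $3$-manifold whose injectivity radii tend to infinity. T.~L\^e \cite{Le} proved the upper bound. On the other hand, J.~Brock and N.~Dunfield \cite{BD} found integer homology spheres converging to $\mathbb H^3$ in the Benjamini--Schramm sense, so local geometry alone does not force \eqref{e.BV}.

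\subsection{Main results}

We denote by $\eta_\phi$ the flow-invariant probability measure on the periodic orbit of $\phi$ in the moduli space of quadratic differentials of unit area. Our main result is the following volume law.

\begin{theorem}\label{t.volume}
Let $\nu$ be an ergodic $\SL_2(\R)$-invariant probability measure on a stratum with zeros of orders $d_i$. Let $\phi_n$ be pseudo-Anosov maps such that $\eta_{\phi_n}$ converges weakly to $\nu$. Then
\[
\lim_{n\to\infty}\frac{\Vol(M_{\phi_n})}{\ell(\phi_n)}=6\pi\kappa=\frac\pi4\sum_i\frac{d_i(d_i+4)}{d_i+2}.
\]
\end{theorem}

The limit depends only on the stratum. In particular it is the same for the Masur--Veech measures and for all Teichm\"uller curves in that stratum.

Let $\cM$ be a connected component of a stratum of abelian or holomorphic quadratic differentials, or a closed $\SL_2(\R)$-orbit. A property is \emph{typical} in $\cM$ if the proportion of periodic orbits of period $\le R$ which have it tends to $1$ as $R\to\infty$. A quantity \emph{typically tends to} $a$ if, for every $\eps>0$, it is typically within $\eps$ of $a$.

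\begin{theorem}\label{t.typical}
Equip $\cM$ with its natural invariant probability measure.
\begin{itemize}
\item[i)] The ratio $\Vol(M_\phi)/\ell(\phi)$ typically tends to $6\pi\kappa$.
\item[ii)] If $\lambda_g>0$, then typically $b_1(M_\phi)=1$, and $\log|\Tors H_1(M_\phi)|/\Vol(M_\phi)$ typically tends to
\[
\frac{\Lambda}{6\pi\kappa}=\frac1{6\pi}+\frac{\pi\,\car}{18\,\kappa}.
\]
\end{itemize}
\end{theorem}

The condition $\lambda_g>0$ holds for all components of strata \cite{Fo,Tr}. The principal stratum contains all but a vanishing proportion of the closed Teichm\"uller geodesics of moduli space \cite{EMi,H1}. It has $\kappa=5(g-1)/18$, and its Siegel--Veech constant tends to $1/4$ as $g\to\infty$ by a theorem of A.~Aggarwal \cite{Ag}. We obtain:

\begin{corollary}\label{c.generic}
For closed Teichm\"uller geodesics in the moduli space of genus $g$, ordered by length, $\Vol(M_\phi)/\ell(\phi)$ typically tends to $5\pi(g-1)/3$. The ratio $\log|\Tors H_1(M_\phi)|/\Vol(M_\phi)$ typically tends to a number $r_g$, and
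\[
r_g=\frac1{6\pi}+\frac{\pi}{20\,g}+o(1/g)\qquad\text{as }g\to\infty.
\]
\end{corollary}

Thus the typical volume is exactly $5/18$ of the bound \eqref{e.KM}.

As another example, consider the origamis in $\mathcal H(4)$ with simple spectrum found in \cite[Theorem~1.3]{MMY}. They have $\kappa=2/5$, and $\Lambda$ is $8/5$ in the odd component and $9/5$ in the hyperelliptic one \cite{CM}. For their typical affine maps, the volume is therefore asymptotic to $\frac{12\pi}5\ell(\phi)$. The ratio of logarithmic torsion to volume tends to $2/3\pi$ and to $3/4\pi$ respectively.

Origamis also give the corresponding law in genus one.

\begin{corollary}\label{c.torus}
For $A\in\SL_2(\Z)$ hyperbolic, with spectral radius $e^{\ell(A)}$, let $N_A$ be the once-punctured torus bundle with monodromy $A$. For closed geodesics on the modular surface, $\Vol(N_A)/\ell(A)$ typically tends to $\pi/2$.
\end{corollary}

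The manifolds in Corollary~\ref{c.generic} may have short closed geodesics. In the last section, we remove these by an argument which is uniform over all covers of a given origami.

\begin{theorem}\label{t.BV}
There are closed hyperbolic $3$-manifolds $M_j$ whose injectivity radii tend to infinity and which satisfy
\[
\lim_{j\to\infty}\frac{\log|\Tors H_1(M_j)|}{\Vol(M_j)}=\frac1{6\pi}.
\]
Given any origami $\cO$ of genus $\ge2$, they can be chosen to be mapping tori of affine homeomorphisms of finite unramified covers of $\cO$.
\end{theorem}

We know of no earlier sequence of closed hyperbolic $3$-manifolds with injectivity radii tending to infinity for which \eqref{e.BV} has been proved.

\subsection{Questions and comments}

\begin{remark}
The manifolds $M_j$ are not constructed as covers of a single $3$-manifold. Theorem~\ref{t.BV} therefore does not prove the conjectures of \cite{BV,Lu}. It does not use $L^2$-torsion either: the constant $1/6\pi$ comes from comparing Theorem~\ref{t.volume} with \eqref{e.EKZ}.
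\end{remark}

\begin{remark}
Theorem~\ref{t.volume} rests on an exact identity (Theorem~\ref{t.mean}). The $\nu$-average of the renormalized volume of the quasi-Fuchsian manifold bounded by the two ends of a Teichm\"uller segment of length $t$ is $6\pi\kappa\log\cosh t$.

The use of renormalized volume for mapping tori is taken from \cite{KM,BB}. Averaging over circles in Teichm\"uller discs is the method of Kontsevich and Forni \cite{Ko,Fo}. Principal values of projective connections in flat coordinates occur in the theory of the Bergman tau function \cite{KK}. Renormalized volume is a potential for the Weil--Petersson form \cite{TT}, so for Teichm\"uller curves the identity is closely related to Wolpert's description of the Weil--Petersson class \cite{Wo} and to the degree computations of \cite{CM}.
\end{remark}

\begin{remark}
For abelian strata, U.~Hamenst\"adt \cite{H2} proved that the eigenvalues of typical periodic orbits approximate the Lyapunov exponents. In that case, part ii) of Theorem~\ref{t.typical} follows from part i) and her result. We give a proof which covers all cases at once.
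\end{remark}

\begin{question}
Can the maps in Theorem~\ref{t.BV} be taken to be lifts of powers of a single affine homeomorphism of $\cO$?
\end{question}

\subsection{Outline of the paper}

Section~\ref{s.background} fixes notation and states the results on periodic orbits and quasi-Fuchsian manifolds that we use. The mean renormalized volume is computed in Section~\ref{s.mean}. In Section~\ref{s.volume}, we pass from averages to periodic orbits with the help of the ending lamination theorem. This proves Theorem~\ref{t.volume}, Theorem~\ref{t.typical}~i) and Corollary~\ref{c.torus}. Section~\ref{s.torsion} gives estimates for the growth of Lagrangian subspaces whose errors are linear in the genus, and deduces Theorem~\ref{t.typical}~ii). These estimates are applied to covers of an origami in Section~\ref{s.covers}, where Theorem~\ref{t.BV} is proved.

\section{Background and notations}\label{s.background}

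\subsection{Teichm\"uller discs}\label{ss.discs}

Let $\cT$ be the Teichm\"uller space of $S$, with the Teichm\"uller distance $d$, and let $\Mod$ be the mapping class group. Let $\wt\cQ$ be the bundle of holomorphic quadratic differentials of unit area over $\cT$, and $\cQ=\wt\cQ/\Mod$. We write $X(q)\in\cT$ for the base point of $q$. A \emph{flat coordinate} is a local coordinate $z$ with $q=dz^2$, and $dA_z$ is its area element. A zero of order $d_i$ has cone angle $2\pi\beta_i$, where $\beta_i=(d_i+2)/2$. Note that
\begin{equation}\label{e.kappa}
6\pi\kappa=\frac\pi2\sum_i\big(\beta_i-\beta_i^{-1}\big).
\end{equation}

The Teichm\"uller flow is $g_t=\mathrm{diag}(e^t,e^{-t})$. The tangent vector to $t\mapsto X(g_tq)$ at $t=0$ is the Beltrami differential $\bar q/|q|$.

Given $q$ and $\tau$ in the unit disc $\D$, let $X_\tau$ be the Riemann surface with charts $\zeta=z+\tau\bar z$. The map $\tau\mapsto X_\tau$ is holomorphic, and it induces on $\D$ the metric of curvature $-4$. If $\tau=e^{i\theta}\tanh t$, then $X_\tau=X(q_\tau)$ with $q_\tau:=g_t(e^{-i\theta}q)$, and a flat coordinate of $q_\tau$ is
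\begin{equation}\label{e.xi}
\xi=e^{-i\theta/2}\cosh t\cdot\zeta .
\end{equation}

Throughout, $\nu$ is an ergodic $\SL_2(\R)$-invariant probability measure on a stratum. The flow $g_t$ is mixing for $\nu$ by the Howe--Moore theorem. If $\sys(q)$ denotes the length of a shortest saddle connection, then $1/\sys$ is $\nu$-integrable \cite{EMa} (for quadratic differentials, pass to the orientation double cover).

\subsection{Periodic orbits}

Let $\cM$ be as in Theorem~\ref{t.typical}, and let $h$ be the complex dimension of the cone over $\cM$. Closed orbits are taken in $\cQ$; they have $h=2$. Let $\cP(R)$ be the set of periodic orbits in $\cM$ of period $\le R$. The monodromy $\phi$ of a periodic orbit is defined up to conjugacy and a finite group of automorphisms, and our statements hold for every choice. We use two facts:
\begin{itemize}
\item[(P1)] $\#\cP(R)$ is comparable to $e^{hR}/R$ as $R\to\infty$;
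\item[(P2)] the average of the $\eta_\phi$ over $\cP(R)$, weighted by the periods, converges weakly to $\nu$.
\end{itemize}
For strata these are results of \cite{H1,EMi,EMR}. For closed orbits they are the prime geodesic and equidistribution theorems for hyperbolic surfaces of finite area; see \cite{Ro}. By (P1), all but a vanishing proportion of $\cP(R)$ has period at least $R/2$.

\subsection{The Hodge norm}

Each $X\in\cT$ defines a Hodge norm on $H^1(S,\R)$. With respect to the norms at $X$ and $Y$, the identity map has singular values $e^{\pm s_1},\dots,e^{\pm s_g}$, with $0\le s_i\le d(X,Y)$ \cite{Fo}. Put
\[
N(X,Y)=\sum_i s_i,\qquad D(X,Y)=\sum_i\log\cosh s_i .
\]
Then $N$ is the logarithm of the norm of the identity on $\wedge^gH^1(S,\R)$. It is a $\Mod$-invariant pseudo-distance, and
\begin{equation}\label{e.ND}
N\le g\cdot d,\qquad 0\le N-D\le g\log2 .
\end{equation}
By Kingman's theorem, $\frac1tN(X(q),X(g_tq))$ tends to $\Lambda$ almost everywhere and in $L^1(\nu)$, and its integral is at least $\Lambda$ for every $t>0$.

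\subsection{Renormalized volume}

For $X,Y\in\cT$, let $QF(X,Y)$ be the quasi-Fuchsian manifold with conformal boundary $X\sqcup\overline Y$. Let $U$ be a conformal map from the universal cover of $X$ onto the upper half-plane. Let $W$ be the conformal identification of that cover with the corresponding component of the domain of discontinuity. The Schwarzian derivative
\[
\sigma(X,Y)=\{W,U\}\,dU^2=\big(\{W,z\}-\{U,z\}\big)\,dz^2
\]
is a holomorphic quadratic differential on $X$. By the Kraus--Nehari inequality, its hyperbolic sup norm is at most $3/2$, so $\int_X|\sigma(X,Y)|\le6\pi(g-1)$.

Let $V(X,Y)$ be the renormalized volume of $QF(X,Y)$, normalized by $V(X,X)=0$. We need the following properties.
\begin{itemize}
\item[(V1)] The function $V$ is smooth. Its derivative with respect to $X$ in the direction of a Beltrami differential $\mu$ is $\re\int_X\sigma(X,Y)\mu$ \cite{TT,KS}. We use the normalization of \cite{BBB}.
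\item[(V2)] For $\phi$ pseudo-Anosov, $V(\phi^{2k}X,X)/2k\to\Vol(M_\phi)$ as $k\to\infty$. This is proved in \cite{BB,KM} for the volume of the convex core, which differs from $V$ by a bounded amount \cite{Sc}.
\end{itemize}
For $q\in\wt\cQ$ and $t\ge0$, set
\[
b(q,t)=\re\int_{X(q)}\sigma\big(X(q),X(g_{-t}q)\big)\,\frac{\bar q}{|q|}.
\]
This function is $\Mod$-invariant and bounded by $6\pi(g-1)$. By (V1),
\begin{equation}\label{e.Vb}
V\big(X(g_Tq),X(q)\big)=\int_0^Tb(g_tq,t)\,dt .
\end{equation}

\section{The mean renormalized volume}\label{s.mean}

\begin{theorem}\label{t.mean}
For every $t\ge0$,
\[
\int b(q,t)\,d\nu=6\pi\kappa\tanh t
\qquad\text{and}\qquad
\int V\big(X(g_tq),X(q)\big)\,d\nu=6\pi\kappa\log\cosh t .
\]
\end{theorem}

To prove this, we separate the contributions of $\{W,z\}$ and $\{U,z\}$ to $b$. The second one averages to zero under rotations. The first one is holomorphic along Teichm\"uller discs, up to an explicit term coming from the zeros.

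\subsection{A principal value}

Let $q\in\wt\cQ$, and let $W$ be an injective holomorphic map from the universal cover of $X(q)$ to the Riemann sphere, equivariant under a representation into the M\"obius group. This covers both maps $U$ and $W$ above. Flat coordinates differ by $z\mapsto\pm z+c$, so $\{W,z\}$ is a well-defined holomorphic function away from the zeros of $q$. Let $r$ be the flat distance to the set of zeros, and put
\[
I(W,q)=\lim_{\eps\to0}\int_{r>\eps}\{W,z\}\,dA_z .
\]

\begin{lemma}\label{l.pv}
\begin{itemize}
\item[a)] One has $|\{W,z\}|\le6/r^2$.
\item[b)] Let $z$ be centred at a zero of angle $2\pi\beta$, and let $c=\frac12(1-\beta^{-2})$. For $|z|\le r_0\le\frac12\sys(q)$,
\[
\big|z^2\{W,z\}-c\big|\le7\,(|z|/r_0)^{1/\beta}.
\]
\item[c)] The limit $I(W,q)$ exists, and $|I(W,q)|\le C(1+|\log\sys(q)|)$ with $C$ depending only on $g$.
\end{itemize}
\end{lemma}

\begin{proof}
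The ball of radius $r(x)$ about a point $x$ of the universal cover is a Euclidean disc on which $W$ is univalent. So a) is the Kraus--Nehari inequality.

Near a zero, $w=z^{1/\beta}$ is a holomorphic coordinate, and $\{w,z\}=c/z^2$. The chain rule for Schwarzians gives
\[
z^2\{W,z\}=c+\beta^{-2}w^2\{W,w\}.
\]
On $|z|<r_0$ we have $r=|z|$, so this holomorphic function of $w$ is bounded by $6$. The Schwarz lemma gives b).

The cone angle is a multiple of $\pi$, so $z^{-2}$ has mean zero on every circle centred at a zero. By b), the principal value over $\{r<r_0\}$ therefore exists and is bounded in terms of $g$. Take $r_0=\frac12\sys(q)$. The set $\{r\le s\}$ has area at most $\min(1,Cs^2)$. Hence a) bounds the integral over $\{r\ge r_0\}$ by $C(1+|\log r_0|)$.
\end{proof}

\subsection{Averaging over a circle}

Fix $q$, and use the notation of Subsection~\ref{ss.discs}. Let $W_\tau$ be the map associated with the boundary component $X_\tau$ of $QF(X_\tau,X_0)$.

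\begin{proposition}\label{p.circle}
For $\tau=e^{i\theta}\tanh t$,
\[
\frac1{2\pi}\int_0^{2\pi}I(W_\tau,q_\tau)\,d\theta=6\pi\kappa\tanh t .
\]
\end{proposition}

\begin{proof}
Identify the universal cover of $X_0$ with the upper half-plane. We may take for $W_\tau$ the normalized solution of the Beltrami equation with coefficient $\tau\bar q/|q|$ on the upper half-plane and $0$ on the lower one. By the Ahlfors--Bers theorem, $\tau\mapsto W_\tau(x)$ is holomorphic for each $x$.

For a point $x\in S$ which is not a zero, let $G(\tau,x)$ be the value of $\{W_\tau,\zeta\}$ at $x$. Along the horizontal line of $q$ through $x$, with arc length $u$, we have $d\zeta=(1+\tau)\,du$. Thus $G=(1+\tau)^{-2}\{W_\tau,u\}$. The derivatives of $W_\tau$ with respect to $u$ are limits of difference quotients, locally uniformly in $\tau$ by Cauchy's estimates in $\zeta$. Hence $G(\tau,x)$ is holomorphic in $\tau$.

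We now compare two regularizations of the integral of $G$:
\[
A_0(\tau)=\lim_{\eps\to0}\int_{|z|>\eps}G\,dA_z,
\qquad
A(\tau)=\lim_{\eps\to0}\int_{|\zeta|>\eps}G\,dA_z .
\]
In the first, we remove around each zero a disc which is round for $z$. In the second, we remove a disc which is round for $\zeta$.

Apply Lemma~\ref{l.pv}~b) to $q_\tau$. Near a zero of angle $2\pi\beta$ it gives
\[
G=c\,\zeta^{-2}+O\big(|z|^{1/\beta-2}\big),
\]
locally uniformly in $\tau$. Write $z=|z|e^{i\alpha}$ and $s=e^{-2i\alpha}$. Then $\zeta=z(1+\tau s)$, and
\[
|z|^2\zeta^{-2}=\frac{s}{(1+\tau s)^2}=\sum_{k\ge1}k(-\tau)^{k-1}s^k .
\]
This has mean zero in $\alpha\in[0,2\pi\beta]$. So the limit defining $A_0$ exists locally uniformly. Since its domains of integration do not depend on $\tau$, the function $A_0$ is holomorphic.

The condition $|\zeta|>\eps$ means $|z|>\eps/|1+\tau s|$. Integrating in $|z|$ between the two boundaries, we find that the zero contributes
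\[
c\int_0^{2\pi\beta}\frac{s}{(1+\tau s)^2}\,\log|1+\tau s|\,d\alpha
\]
to $A-A_0$. Now
\[
\log|1+\tau s|=\frac12\sum_{k\ge1}\frac{(-1)^{k-1}}k\big(\tau^ks^k+\bar\tau^ks^{-k}\big).
\]
The constant term in $s$ of the integrand is therefore $\frac12\sum_{k\ge1}\tau^{k-1}\bar\tau^k=\frac12\bar\tau/(1-|\tau|^2)$. The contribution of the zero is $\pi\beta c\,\bar\tau/(1-|\tau|^2)$, and $\pi\beta c=\frac\pi2(\beta-\beta^{-1})$. Summing over the zeros and using \eqref{e.kappa}, we get
\begin{equation}\label{e.A}
A(\tau)=A_0(\tau)+6\pi\kappa\,\frac{\bar\tau}{1-|\tau|^2}.
\end{equation}

Finally, \eqref{e.xi} gives
\[
\{W_\tau,\xi\}\,dA_\xi=e^{i\theta}G\,dA_\zeta=e^{i\theta}(1-|\tau|^2)\,G\,dA_z .
\]
Discs which are round for $\xi$ are round for $\zeta$, so \eqref{e.A} yields
\[
I(W_\tau,q_\tau)=e^{i\theta}(1-|\tau|^2)A_0(\tau)+6\pi\kappa\tanh t .
\]
The first term has mean zero in $\theta$, because $A_0$ is holomorphic.
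\end{proof}

\subsection{Proof of Theorem \ref{t.mean}}

Let $f(q)=I(U,q)$, where $U$ is the Fuchsian uniformization of $X(q)$. This function is $\Mod$-invariant. It is $\nu$-integrable by Lemma~\ref{l.pv}~c). It satisfies $f(e^{i\theta}q)=e^{-i\theta}f(q)$, so $\int f\,d\nu=0$.

The base point of $g_{-t}q_\tau$ is $X_0$. In the flat coordinate $\xi$, the Beltrami differential $\bar q_\tau/|q_\tau|$ has coefficient $1$. Hence
\[
b(q_\tau,t)=\re I(W_\tau,q_\tau)-\re f(q_\tau).
\]
Integrate this over $\theta$ and over $q$. The map $q\mapsto q_\tau$ preserves $\nu$, so Proposition~\ref{p.circle} gives the first formula. The second one follows from \eqref{e.Vb}. \qed

\section{Proof of the volume law}\label{s.volume}

\subsection{Boundary values}

Let $\wt\cQ^\circ$ be the set of $q\in\wt\cQ$ without horizontal saddle connections, and let $\cQ^\circ$ be its image in $\cQ$. This set contains all periodic orbits. It has full $\nu$-measure, because a flat surface has saddle connections in only countably many directions.

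\begin{lemma}\label{l.boundary}
There is a bounded continuous $\Mod$-invariant function $b_\infty$ on $\wt\cQ^\circ$ such that $b(q_n,t_n)\to b_\infty(q)$ whenever $q_n\to q\in\wt\cQ^\circ$ and $t_n\to\infty$.
\end{lemma}

\begin{proof}
Put $X_n=X(q_n)$, $Y_n=X(g_{-t_n}q_n)$ and $X=X(q)$. By the Kraus--Nehari bound, every subsequence of $\sigma(X_n,Y_n)$ has a further subsequence converging to a quadratic differential $\sigma$ on $X$. We claim that $\sigma$ depends only on $q$.

The holonomies $\rho_n$ of $QF(X_n,Y_n)$ converge algebraically along this subsequence. The limit $\rho$ is a Kleinian surface group in the closure of the Bers slice of $X$. The developing map of $\sigma$ is a Riemann map onto an invariant component of its domain of discontinuity \cite{Be}.

Let $F_n$ and $F$ be the horizontal measured foliations of $q_n$ and $q$, viewed as measured laminations. Then $F_n\to F$, and $F$ is minimal and filling. The extremal length of $F_n$ on $Y_n$ is $e^{-2t_n}$, so its hyperbolic length on $Y_n$ tends to $0$. By Bers' inequality \cite{Be}, its length in $QF(X_n,Y_n)$ is at most twice as large.

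Thurston's length function is jointly continuous in the representation and the lamination \cite{Br1}. Thus $F$ has length zero for $\rho$, and it is not realized. By the work of Thurston and Bonahon \cite{Bo}, it follows that $\rho$ has no parabolic elements and that the support of $F$ is the ending lamination of the end opposite to $X$. The ending lamination theorem \cite{BCM} says that these end invariants determine $\rho$ up to conjugacy. They therefore determine $\sigma$, which proves the claim.

So $\sigma(X_n,Y_n)\to\sigma$, and $b(q_n,t_n)$ tends to $b_\infty(q):=\re\int_X\sigma\,\bar q/|q|$. Continuity of $b_\infty$ on $\wt\cQ^\circ$ follows from this convergence by a diagonal argument.
\end{proof}

\subsection{Proof of Theorem \ref{t.volume}}

Let $\phi$ be pseudo-Anosov, and choose $q$ with $\phi q=g_{\ell(\phi)}q$. Apply \eqref{e.Vb} with $T=2k\ell(\phi)$, divide by $T$, and let $k\to\infty$. By Lemma~\ref{l.boundary}, $b(\cdot,t)$ converges to $b_\infty$ uniformly on the periodic orbit. Together with (V2), this gives
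\begin{equation}\label{e.integral}
\frac{\Vol(M_\phi)}{\ell(\phi)}=\int b_\infty\,d\eta_\phi .
\end{equation}
On the other hand, Theorem~\ref{t.mean} and dominated convergence give
\[
\int b_\infty\,d\nu=\lim_{t\to\infty}6\pi\kappa\tanh t=6\pi\kappa .
\]
The measures $\eta_{\phi_n}$ and $\nu$ are all carried by $\cQ^\circ$. By the portmanteau theorem, $\eta_{\phi_n}\to\nu$ also as measures on $\cQ^\circ$. As $b_\infty$ is bounded and continuous there, the theorem follows from \eqref{e.integral}. \qed

\subsection{Typical volumes}

Part i) of Theorem~\ref{t.typical} follows from Theorem~\ref{t.volume} and the next standard lemma.

\begin{lemma}\label{l.typical}
For every weak neighbourhood of $\nu$, the measure $\eta_\phi$ typically lies in this neighbourhood.
\end{lemma}

\begin{proof}
Let $f$ be bounded and continuous, and put $f_s=\frac1s\int_0^sf\circ g_t\,dt$. By invariance,
\[
|\eta_\phi(f)-\nu(f)|\le\eta_\phi\big(|f_s-\nu(f)|\big).
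\]
By (P2), the weighted average of the right-hand side over $\cP(R)$ tends to $\nu(|f_s-\nu(f)|)$. By ergodicity, this is arbitrarily small for $s$ large. We conclude with Markov's inequality, since almost all the weights lie between $R/2$ and $R$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c.torus}]
Let $G$ be the quotient of the fundamental group of the punctured torus by a characteristic subgroup of finite index. Let $n$ be the order in $G$ of a loop around the puncture. We can make $n$ arbitrarily large, and we assume $n\ge7$. The corresponding origami has $|G|/n$ zeros, each of angle $2\pi n$. By \eqref{e.kappa}, it has $6\pi\kappa=\frac\pi2|G|(1-n^{-2})$.

Every hyperbolic $A\in\SL_2(\Z)$ lifts to an affine map $\phi$ of this origami. The manifold $M_\phi$ is a Dehn filling of a cover of $N_A$ of degree $|G|$. Every slope on the maximal cusp of $N_A$ has length at least $1$, so the filling slopes have length at least $n$. Dehn filling decreases volume, and \cite[Theorem~1.1]{FKP} bounds the decrease:
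\[
\big(1-(2\pi/n)^2\big)^{3/2}\le\frac{\Vol(M_\phi)}{|G|\Vol(N_A)}\le1 .
\]
Apply Lemma~\ref{l.typical} on the modular surface and Theorem~\ref{t.volume} to $\phi$. Then let $n\to\infty$.
\end{proof}

\section{Lagrangian subspaces and torsion}\label{s.torsion}

\subsection{Growth of a Lagrangian subspace}

Let $L\subset H^1(S,\R)$ be Lagrangian. Let $u_L(X)$ be the logarithm of the Hodge norm at $X$ of a fixed generator of $\wedge^gL$. The \emph{defect}
\[
\dft_L(X,Y)=N(X,Y)-\big(u_L(Y)-u_L(X)\big)
\]
is nonnegative. The next lemma is a form of the Kontsevich--Forni formula \cite{Ko,Fo} at finite time. What matters for us is that its error terms are linear in $g$ and independent of $t$.

\begin{lemma}\label{l.defect}
\begin{itemize}
\item[a)] For all $q$, $L$ and $t$, with $\tau=e^{i\theta}\tanh t$,
\[
\frac1{2\pi}\int_0^{2\pi}\dft_L(X_0,X_\tau)\,d\theta\le g\log2 .
\]
\item[b)] For all $t\ge0$,
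\[
\Lambda t\le\int N\big(X(q),X(g_tq)\big)\,d\nu\le\Lambda t+g\log2 .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Fix $X$ and $L$. Choose a real symplectic basis of homology in which the period matrix $\Pi$ satisfies $\Pi(X)=i\,\mathrm{Id}$, and in which $L$ is the space of classes with vanishing $A$-periods. This is possible because $\mathrm U(g)$ acts transitively on Lagrangian subspaces. The Gram matrix of the Hodge norm on $L$ is $(\im\Pi)^{-1}$, so
\[
u_L(Y)-u_L(X)=-\tfrac12\log\det\im\Pi(Y).
\]
We also have
\[
D(X,Y)=\log\Big|\det\frac{\Pi(Y)+i\,\mathrm{Id}}2\Big|-\tfrac12\log\det\im\Pi(Y).
\]
Indeed, both sides are invariant under the stabilizer $\mathrm U(g)$ of $i\,\mathrm{Id}$ in the Siegel half-space, and they agree at $\Pi=i\,\mathrm{diag}(e^{2s_1},\dots,e^{2s_g})$.

It follows that $u_L-u_L(X)-D(X,\cdot)$ is pluriharmonic and vanishes at $X$. By the mean value property, the average in a) equals the average of $N-D$. So a) follows from \eqref{e.ND}.

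It also follows that the Laplacian of $D(X,\cdot)$ along a Teichm\"uller disc equals that of $u_L$. It is therefore nonnegative and independent of $X$, and it defines a function on $\cQ$. Let $2a$ be the $\nu$-integral of this function. In curvature $-4$, the ratio of the area of a disc of radius $s$ to its circumference is $\frac12\tanh s$. Green's formula and the invariance of $\nu$ give
\[
\int D\big(X(q),X(g_tq)\big)\,d\nu=\int_0^t a\tanh s\,ds=a\log\cosh t .
\]
Dividing by $t$ and letting $t\to\infty$ shows that $a=\Lambda$. The upper bound in b) now follows from \eqref{e.ND}. The lower bound comes from subadditivity.
\end{proof}

In the rest of this section we assume that $\lambda_g>0$. The unstable and stable Oseledets subspaces $E^+(q)$ and $E^-(q)$ are then Lagrangian.

\begin{corollary}\label{c.transverse}
For each Lagrangian subspace $L$, one has $L\cap E^-(q)=0$ for almost every marked differential $q$.
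\end{corollary}

\begin{proof}
If $L\cap E^-(q)\ne0$, then $u_L(X(g_tq))$ grows at a rate at most $\Lambda-2\lambda_g$. Hence $\dft_L(X(q),X(g_tq))\to\infty$. By Lemma~\ref{l.defect}~a) and Fatou's lemma, this happens only on a null subset of each circle $\{e^{i\theta}q\}$. The measure $\nu$ is invariant under rotations, so the corollary follows.
\end{proof}

\subsection{Returns to a box}

We work in the space $\wt\cM$ of marked differentials over $\cM$. Choose a point whose stabilizer $Z\subset\Mod$, a finite group, acts trivially on a neighbourhood of it. Choose small neighbourhoods $B_0\Subset B_1\Subset B_2$ of this point, such that $\phi B_2\cap B_2=\emptyset$ for $\phi\notin Z$. Fix $\eps>0$, and say that $\phi\in\Mod$ is \emph{$R$-bad} if $\det(\phi_*-1)=0$ or
\[
\big|\log|\det(\phi_*-1)|-\Lambda R\big|>\eps R .
\]

\begin{lemma}\label{l.rare}
The measure of the set of $q\in B_2$ such that $g_Rq\in\phi B_2$ for some $R$-bad $\phi$ tends to $0$ as $R\to\infty$.
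\end{lemma}

\begin{proof}
Write $g_Rq=\phi q'$ with $q,q'\in B_2$. Let $C$ be the automorphism of $H^1(S,\R)$ induced by $\phi$ which carries the Hodge norm of $g_Rq$ to that of $q'$. It maps $E^\pm(q)$ to $E^\pm(q')$, and $|\det(C-1)|=|\det(\phi_*-1)|$. The Hodge norms on $B_2$ are all comparable to a fixed norm.

By the Oseledets theorem, the following holds outside a set of $q$ whose measure tends to $0$. The maps $C|_{E^-(q)}$ and $C^{-1}|_{E^+(q')}$ have norm at most $e^{-\lambda_gR/2}$, and the logarithm of the Jacobian $J$ of $C|_{E^+(q)}$ is within $\eps R/2$ of $\Lambda R$.

By mixing, the joint distribution of $(E^-(q),E^+(q'))$ converges to the product of the two distributions. For this product, the two subspaces are almost surely transverse, by Corollary~\ref{c.transverse}. So, for $\alpha>0$ small and $R$ large, the angles of $E^-(q)$ with both $E^+(q)$ and $E^+(q')$ are at least $\alpha$, outside a set of arbitrarily small measure.

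On $E^-(q)$, the map $C-1$ is exponentially close to $-1$. On $E^+(q)$, it is the composition of $C:E^+(q)\to E^+(q')$ with $1-C^{-1}$, which is exponentially close to the inclusion of $E^+(q')$. Hence $|\det(C-1)|/J$ lies between two positive constants depending only on $\alpha$. Thus $\phi$ is not $R$-bad when $R$ is large.
\end{proof}

\begin{lemma}\label{l.box}
There is $c>0$ such that, if $R\ge0$ and $g_RB_1\cap\phi B_1\ne\emptyset$, then
\[
\nu\big(B_2\cap g_{-R}\phi B_2\big)\ge c\,e^{-hR}.
\]
\end{lemma}

\begin{proof}
In period coordinates, the cone over $\wt\cM$ is modelled on $P\times P$, where $P$ is a real vector space of dimension $h$. The flow acts by $(x,y)\mapsto(e^tx,e^{-t}y)$. Mapping classes preserve the Lebesgue measure on $P$, and $\nu$ is the cone measure of the Lebesgue measure on $P\times P$. Following \cite{AGY}, we use the continuous equivariant family of norms
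\[
\|v\|_q=\sup_\gamma\frac{|v(\gamma)|}{|\mathrm{hol}_q(\gamma)|},
\]
where $\gamma$ runs over the saddle connections of $q$.

Let $q\in B_1$ with $g_Rq\in\phi B_1$. For a small constant $r$, consider the set of $(x,y)$ such that
\[
\|(e^Rx,0)\|_{g_Rq}<r,\qquad\|(0,y)\|_q<r .
\]
Its Lebesgue measure is at least a constant times $e^{-hR}$. Comparing the suprema term by term, we see that
\[
\|(x,0)\|_q\le\|(e^Rx,0)\|_{g_Rq},\qquad\|(0,e^{-R}y)\|_{g_Rq}\le\|(0,y)\|_q .
\]
So $q+(x,y)$ lies in the cone over $B_2$, and its image $g_Rq+(e^Rx,e^{-R}y)$ lies in the cone over $\phi B_2$. The areas of these surfaces are close to $1$, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{t.typical} ii)}

The sets $B_2\cap g_{-R}\phi B_2$ overlap with multiplicity at most $|Z|$. By Lemmas~\ref{l.rare} and~\ref{l.box}, the number of $R$-bad $\phi$ with $g_RB_1\cap\phi B_1\ne\emptyset$ is $o(e^{hR})$.

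Call a periodic orbit of period $T$ \emph{exceptional} if it has a monodromy for which $\log|\det(\phi_*-1)|$ is not within $2\eps T$ of $\Lambda T$. Choose $\delta>0$ such that $g_sB_0\subset B_1$ for $|s|\le\delta$. Consider the exceptional orbits with period in $[R,R+\delta]$, for $R$ large. Each lift of such an orbit which meets $B_0$ is an axis of an $R$-bad $\phi$ with $g_RB_1\cap\phi B_1\ne\emptyset$.

A pseudo-Anosov map has a unique axis, up to the sign of an abelian differential, and this axis spends a bounded time in $B_0$. So the total time spent by these orbits in the image of $B_0$ is $o(e^{hR})$. Summing over intervals of length $\delta$, we get the same bound for all the exceptional orbits in $\cP(R)$.

By Lemma~\ref{l.typical}, all but a vanishing proportion of the orbits in $\cP(R)$ spend a time at least $c'R$ in the image of $B_0$, for some $c'>0$. Only $o(e^{hR}/R)$ of these can be exceptional. By (P1), a typical orbit is not exceptional.

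For an orbit which is not exceptional, $\phi_*-1$ is injective. Thus $b_1(M_\phi)=1$ and $|\Tors H_1(M_\phi)|=|\det(\phi_*-1)|$. Since $\eps$ is arbitrary, $\log|\Tors H_1(M_\phi)|/\ell(\phi)$ typically tends to $\Lambda$. We conclude by part i) and \eqref{e.EKZ}. \qed

\section{Covers of an origami}\label{s.covers}

\subsection{The tower}

Let $\cO$ be an origami of genus $\ge2$, with affine group $\Gamma$. This group acts as a lattice, with finite kernel, on the Teichm\"uller disc $\D$ of $\cO$. From now on, $\nu$ is the invariant probability measure on $\Gamma\backslash T^1\D$, and $\kappa$ is the constant of the stratum of $\cO$.

Choose a decreasing sequence of characteristic subgroups $H_n$ of finite index $D_n$ in $\pi_1(\cO)$, with trivial intersection. Let $\cO_n\to\cO$ be the corresponding covers. The genus $G_n$ of $\cO_n$ is comparable to $D_n$. Every $\phi\in\Gamma$ lifts to an affine map $\tilde\phi$ of $\cO_n$, and $M_{\tilde\phi}$ covers $M_\phi$ with degree $D_n$.

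We identify the Teichm\"uller disc of $\cO_n$ with $\D$. We write $N_n$ for the $\Gamma$-invariant pseudo-distance on $\D$ given by the Hodge norms of $\cO_n$, and $\Lambda_n$ for the sum of the exponents of $\cO_n$. These exponents are allowed to vanish.

\begin{lemma}\label{l.tower}
One has $\Lambda_n/D_n\to\kappa$.
\end{lemma}

\begin{proof}
The covers are unramified, so the first term of \eqref{e.EKZ} for $\cO_n$ is $D_n\kappa$. By \cite[Corollary~8]{EKZ}, the second term is the average, over the $\SL_2(\Z)$-orbit of $\cO_n$, of the sum of the ratios height/circumference of the horizontal cylinders.

Up to $\Gamma$, there are finitely many cylinders in $\cO$. As the $H_n$ are characteristic and have trivial intersection, the smallest order $L_n$ of a core curve in $\pi_1(\cO)/H_n$ tends to infinity. A cylinder whose core curve has order $L$ lifts to $D_n/L$ cylinders, and in each of them the ratio is divided by $L$. So the second term is $O(D_n/L_n^2)$.
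\end{proof}

For a lift $\tilde\phi$, let $m(\tilde\phi)=\sum\max(0,\log|\alpha|)$, where $\alpha$ runs over the eigenvalues of $\tilde\phi_*$. This is the logarithm of the spectral radius of $\wedge^{G_n}\tilde\phi_*$. We use the classical formula for the torsion of cyclic covers (see \cite{SW,Rai}), which holds whether or not some eigenvalues are roots of unity:
\begin{equation}\label{e.cyclic}
\lim_{k\to\infty}\frac1k\log\big|\Tors H_1(M_{\tilde\phi^k})\big|=m(\tilde\phi).
\end{equation}

\subsection{Periodic orbits in compact sets chosen before the cover}

The order of the quantifiers in the next statement is what will allow us to control the injectivity radius.

\begin{proposition}\label{p.uniform}
There are compact sets $K_j\subset\Gamma\backslash T^1\D$ with the following property. For every sequence of integers $n_j$, there are pseudo-Anosov maps $\phi_j\in\Gamma$, with lifts $\tilde\phi_j$ to $\cO_{n_j}$, such that the periodic orbit of $\phi_j$ lies in $K_j$, the measures $\eta_{\phi_j}$ converge to $\nu$, and
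\[
\frac1{G_{n_j}}\Big(\frac{m(\tilde\phi_j)}{\ell(\phi_j)}-\Lambda_{n_j}\Big)\longrightarrow0 .
\]
\end{proposition}

\begin{proof}
Put
\[
a_n=\frac{\Lambda_n}{G_n},\qquad\psi_{n,t}(q)=\frac{N_n\big(X(q),X(g_tq)\big)}{G_n\,t}\in[0,1].
\]

\emph{Step 1: estimates uniform in $n$.} By Lemma~\ref{l.defect}~b),
\[
a_n\le\nu(\psi_{n,s})\le a_n+\frac{\log2}{s}.
\]
By \eqref{e.ND}, for fixed $s$ the functions $\psi_{n,s}$ are equicontinuous. Hence $\eta(\psi_{n,s})\to\nu(\psi_{n,s})$ uniformly in $n$ as $\eta\to\nu$ weakly.

Let $\eta_{q,t}$ be the normalized length measure on the orbit segment from $q$ to $g_tq$. Cut this segment into pieces of length $s$, apply the triangle inequality, and average over the position of the cuts. This gives
\begin{equation}\label{e.sub}
\psi_{n,t}(q)\le\eta_{q,t}(\psi_{n,s})+2s/t .
\end{equation}
Letting $t\to\infty$ on a periodic orbit, we get $m(\tilde\phi)/(G_n\ell(\phi))\le\eta_\phi(\psi_{n,s})$. Since $s$ is arbitrary,
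\begin{equation}\label{e.upper}
\frac{m(\tilde\phi)}{G_n\,\ell(\phi)}\le a_n+o(1)\qquad\text{as }\eta_\phi\to\nu,\text{ uniformly in }n .
\end{equation}
In the same way, \eqref{e.sub} and Birkhoff's theorem show that $\limsup_{t}\sup_n(\psi_{n,t}-a_n)\le0$ almost everywhere. The functions $\psi_{n,t}-a_n$ are bounded and have nonnegative mean. Therefore
\begin{equation}\label{e.L1}
\sup_n\|\psi_{n,t}-a_n\|_{L^1(\nu)}\longrightarrow0\qquad\text{as }t\to\infty .
\end{equation}

\emph{Step 2: a finite set of generators.} Fix a small ball $B\subset T^1\D$ whose $\Gamma$-translates are disjoint or equal. Let $o\in\D$ be the base point of its centre. Fix a distance inducing the weak topology on probability measures.

Let $B_T$ be the set of $q\in B$ such that $g_Tq\in\Gamma B$ and $\eta_{q,T}$ is within $\eps_T$ of $\nu$. By mixing and Birkhoff's theorem, we can choose $\eps_T\to0$ so that $\nu(B_T)\to\nu(B)^2>0$. For $q\in B_T$, choose measurably $\gamma(q)\in\Gamma$ with $g_Tq\in\gamma(q)B$. For fixed $T$, the set $\mathcal A_T$ of these elements is finite.

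Take $B$ small and $T$ large. The closing lemma in the hyperbolic plane then shows that every product $\phi=\gamma(q_1)\cdots\gamma(q_k)$ is hyperbolic, with $|\ell(\phi)-kT|\le k$. Its periodic orbit consists of $k$ arcs. Up to a bounded time shift, the $i$-th arc follows $g_tq_i$, $0\le t\le T$, at distance $O(e^{-\min(t,T-t)})$.

So all these periodic orbits lie in a compact set $K_T$ which depends only on $T$. Moreover $\eta_\phi\to\nu$ as $T\to\infty$, uniformly over all products.

\emph{Step 3: expected growth in one step.} Let $L\subset H^1(\cO_n,\R)$ be any Lagrangian subspace. The function $u_L$ is $G_n$-Lipschitz on $\D$. For $q\in B_T$, we thus have
\[
u_L(\gamma(q)o)-u_L(o)\ge G_nT\,\psi_{n,T}(q)-\dft_L\big(X(q),X(g_Tq)\big)-O(G_n).
\]
The defect is nonnegative. Its integral over $B_T$ is therefore at most its integral over the union of the circles meeting $B$, which is $O(G_n)$ by Lemma~\ref{l.defect}~a). Using \eqref{e.L1}, we find positive numbers $\eps'_T\to0$, independent of $n$ and of $L$, such that
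\begin{equation}\label{e.step}
\frac1{\nu(B_T)}\int_{B_T}\big(u_L(\gamma(q)o)-u_L(o)\big)\,d\nu(q)\ge G_nT\,(a_n-\eps'_T).
\end{equation}

\emph{Step 4: products.} Fix $n$, and choose a lift to $\cO_n$ of each element of $\mathcal A_T$. Lift products accordingly. Let $q_1,q_2,\dots$ be independent and uniformly distributed in $B_T$, and put $\pi_k=\gamma(q_1)\cdots\gamma(q_k)$. Then
\[
u_L(\pi_ko)-u_L(\pi_{k-1}o)=u_{L'}(\gamma(q_k)o)-u_{L'}(o),
\]
where $L'$ is the image of $L$ under the inverse of the lift of $\pi_{k-1}$. This subspace is independent of $q_k$. By \eqref{e.step}, the expectation of $u_L(\pi_ko)-u_L(o)$ is at least $kG_nT(a_n-\eps'_T)$. So the same lower bound holds for $N_n(o,\pi_ko)$ for some choice of $q_1,\dots,q_k$.

Now $N_n(o,\pi_ko)$ is the logarithm of the operator norm of the lift of $\pi_k$ on $\wedge^{G_n}H^1(\cO_n,\R)$. The joint spectral radius of the lifted generators on this space is thus at least $\exp(G_nT(a_n-\eps'_T))$. By the Berger--Wang theorem \cite{BW}, the joint spectral radius of a finite set of matrices is the supremum of the $k$-th roots of the spectral radii of products of length $k$, over all $k$. Hence some product $\phi$, of some length $k$, satisfies
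\[
m(\tilde\phi)\ge kG_nT\,(a_n-2\eps'_T).
\]

We apply this with $T=j$ and $n=n_j$, for $j$ large. The proposition follows from Step~2 and from the upper bound \eqref{e.upper}.
\end{proof}

\subsection{Short geodesics}

\begin{lemma}\label{l.short}
Let $K\subset\Gamma\backslash T^1\D$ be compact and let $R>0$. For all large $n$ the following holds. If $\phi\in\Gamma$ has its periodic orbit in $K$ and $\tilde\phi$ is a lift to $\cO_n$, then, for all large $k$, the manifold $M_{\tilde\phi^k}$ has no closed geodesic of length $\le R$.
\end{lemma}

\begin{proof}
Let $q$ lie on the axis of $\phi$. The infinite cyclic cover $S\times\R$ of $M_\phi$ carries the singular Sol metric $e^{2t}dx^2+e^{-2t}dy^2+dt^2$, where $x+iy$ is a flat coordinate of $q$. The axis stays over a compact part of moduli space. So the injectivity radius of the hyperbolic metric on this cover is bounded below in terms of $K$ \cite{Mi2,Ra}. By \cite{Mi1}, the two metrics are then equivariantly quasi-isometric on the universal cover, with constants depending only on $K$.

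Suppose that $\alpha\in\pi_1(\cO)$ is nontrivial and has hyperbolic translation length $\le R$. Then it is represented by a loop of Sol length at most $R'=R'(K,R)$. The coordinate $t$ varies by at most $R'$ on this loop. So $\alpha$ has flat length at most $R'e^{R'}$ on some surface $g_tq$. As $g_tq$ projects into $K$, some image of $\alpha$ under $\Gamma$ has flat length on $\cO$ bounded in terms of $K$ and $R$.

There are only finitely many nontrivial conjugacy classes with this bound. For $n$ large, none of them meets $H_n$. As $H_n$ is characteristic, $\alpha\notin H_n$. Thus no closed geodesic of length $\le R$ in $M_{\tilde\phi^k}$ is homotopic into the fibre.

Any other closed geodesic projects to a loop in $M_{\tilde\phi}$ which winds at least $k$ times around the base circle. Integrating a closed $1$-form that represents the fibration, we see that its length is at least $ck$, where $c>0$ depends only on $\tilde\phi$. This exceeds $R$ for large $k$.
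\end{proof}

\subsection{Proof of Theorem \ref{t.BV}}

Let $K_j$ be given by Proposition~\ref{p.uniform}. Choose $n_j\ge j$ such that Lemma~\ref{l.short} holds for $K=K_j$, $R=j$ and $n=n_j$. Let $\phi_j$ and $\tilde\phi_j$ be the maps that the proposition provides for this sequence. By Lemma~\ref{l.tower} and Theorem~\ref{t.volume},
\[
\frac{m(\tilde\phi_j)}{D_{n_j}\ell(\phi_j)}\longrightarrow\kappa,
\qquad
\frac{\Vol(M_{\tilde\phi_j})}{D_{n_j}\ell(\phi_j)}=\frac{\Vol(M_{\phi_j})}{\ell(\phi_j)}\longrightarrow6\pi\kappa .
\]
Let $M_j$ be the mapping torus of $\tilde\phi_j^{\,k_j}$, so that $\Vol(M_j)=k_j\Vol(M_{\tilde\phi_j})$. By Lemma~\ref{l.short} and \eqref{e.cyclic}, we can take $k_j$ so large that $M_j$ has no closed geodesic of length $\le j$ and
\[
\Big|\frac1{k_j}\log|\Tors H_1(M_j)|-m(\tilde\phi_j)\Big|\le\ell(\phi_j).
\]
The injectivity radius of $M_j$ is then at least $j/2$. Since $D_{n_j}\to\infty$ and $\kappa>0$,
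\[
\frac{\log|\Tors H_1(M_j)|}{\Vol(M_j)}\longrightarrow\frac{\kappa}{6\pi\kappa}=\frac1{6\pi}.
\]
This completes the proof. \qed

\begin{thebibliography}{MMY}

\bibitem[Ag]{Ag} A. Aggarwal, \emph{Large genus asymptotics for intersection numbers and principal strata volumes of quadratic differentials}, Invent. Math. \textbf{226} (2021).

\bibitem[AGY]{AGY} A. Avila, S. Gou\"ezel and J.-C. Yoccoz, \emph{Exponential mixing for the Teichm\"uller flow}, Publ. Math. IH\'ES \textbf{104} (2006).

\bibitem[AV]{AV} A. Avila and M. Viana, \emph{Simplicity of Lyapunov spectra: proof of the Zorich--Kontsevich conjecture}, Acta Math. \textbf{198} (2007).

\bibitem[B+]{Baik} H. Baik, D. Bauer, I. Gekhtman, U. Hamenst\"adt, S. Hensel, T. Kastenholz, B. Petri and D. Valenzuela, \emph{Exponential torsion growth for random $3$-manifolds}, Int. Math. Res. Not. (2018).

\bibitem[BW]{BW} M. Berger and Y. Wang, \emph{Bounded semigroups of matrices}, Linear Algebra Appl. \textbf{166} (1992).

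\bibitem[BV]{BV} N. Bergeron and A. Venkatesh, \emph{The asymptotic growth of torsion homology for arithmetic groups}, J. Inst. Math. Jussieu \textbf{12} (2013).

\bibitem[Be]{Be} L. Bers, \emph{On boundaries of Teichm\"uller spaces and on Kleinian groups I}, Ann. of Math. \textbf{91} (1970).

\bibitem[Bo]{Bo} F. Bonahon, \emph{Bouts des vari\'et\'es hyperboliques de dimension $3$}, Ann. of Math. \textbf{124} (1986).

\bibitem[BBB]{BBB} M. Bridgeman, J. Brock and K. Bromberg, \emph{Schwarzian derivatives, projective structures, and the Weil--Petersson gradient flow for renormalized volume}, Duke Math. J. \textbf{168} (2019).

\bibitem[Br1]{Br1} J. Brock, \emph{Continuity of Thurston's length function}, Geom. Funct. Anal. \textbf{10} (2000).

\bibitem[Br2]{Br2} J. Brock, \emph{Weil--Petersson translation distance and volumes of mapping tori}, Comm. Anal. Geom. \textbf{11} (2003).

\bibitem[BB]{BB} J. Brock and K. Bromberg, \emph{Inflexibility, Weil--Petersson distance, and volumes of fibered $3$-manifolds}, Math. Res. Lett. \textbf{23} (2016).

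\bibitem[BCM]{BCM} J. Brock, R. Canary and Y. Minsky, \emph{The classification of Kleinian surface groups, II: the ending lamination conjecture}, Ann. of Math. \textbf{176} (2012).

\bibitem[BD]{BD} J. Brock and N. Dunfield, \emph{Injectivity radii of hyperbolic integer homology $3$-spheres}, Geom. Topol. \textbf{19} (2015).

\bibitem[CM]{CM} D. Chen and M. M\"oller, \emph{Nonvarying sums of Lyapunov exponents of Abelian differentials in low genus}, Geom. Topol. \textbf{16} (2012).

\bibitem[EKZ]{EKZ} A. Eskin, M. Kontsevich and A. Zorich, \emph{Sum of Lyapunov exponents of the Hodge bundle with respect to the Teichm\"uller geodesic flow}, Publ. Math. IH\'ES \textbf{120} (2014).

\bibitem[EMa]{EMa} A. Eskin and H. Masur, \emph{Asymptotic formulas on flat surfaces}, Ergodic Theory Dynam. Systems \textbf{21} (2001).

\bibitem[EMi]{EMi} A. Eskin and M. Mirzakhani, \emph{Counting closed geodesics in moduli space}, J. Mod. Dyn. \textbf{5} (2011).

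\bibitem[EMR]{EMR} A. Eskin, M. Mirzakhani and K. Rafi, \emph{Counting closed geodesics in strata}, Invent. Math. \textbf{215} (2019).

\bibitem[Fo]{Fo} G. Forni, \emph{Deviation of ergodic averages for area-preserving flows on surfaces of higher genus}, Ann. of Math. \textbf{155} (2002).

\bibitem[FKP]{FKP} D. Futer, E. Kalfagianni and J. Purcell, \emph{Dehn filling, volume, and the Jones polynomial}, J. Differential Geom. \textbf{78} (2008).

\bibitem[H1]{H1} U. Hamenst\"adt, \emph{Bowen's construction for the Teichm\"uller flow}, J. Mod. Dyn. \textbf{7} (2013).

\bibitem[H2]{H2} U. Hamenst\"adt, \emph{Typical properties of periodic Teichm\"uller geodesics: Lyapunov exponents}, Ergodic Theory Dynam. Systems \textbf{43} (2023).

\bibitem[KM]{KM} S. Kojima and G. McShane, \emph{Normalized entropy versus volume for pseudo-Anosovs}, Geom. Topol. \textbf{22} (2018).

\bibitem[KK]{KK} A. Kokotov and D. Korotkin, \emph{Tau-functions on spaces of Abelian differentials and higher genus generalizations of Ray--Singer formula}, J. Differential Geom. \textbf{82} (2009).

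\bibitem[Ko]{Ko} M. Kontsevich, \emph{Lyapunov exponents and Hodge theory}, in The Mathematical Beauty of Physics, World Scientific, 1997.

\bibitem[KS]{KS} K. Krasnov and J.-M. Schlenker, \emph{On the renormalized volume of hyperbolic $3$-manifolds}, Comm. Math. Phys. \textbf{279} (2008).

\bibitem[Le]{Le} T. L\^e, \emph{Growth of homology torsion in finite coverings and hyperbolic volume}, Ann. Inst. Fourier \textbf{68} (2018).

\bibitem[Lu]{Lu} W. L\"uck, \emph{Approximating $L^2$-invariants by their classical counterparts}, EMS Surv. Math. Sci. \textbf{3} (2016).

\bibitem[MMY]{MMY} C. Matheus, M. M\"oller and J.-C. Yoccoz, \emph{A criterion for the simplicity of the Lyapunov spectrum of square-tiled surfaces}, Invent. Math. \textbf{202} (2015).

\bibitem[Mi1]{Mi1} Y. Minsky, \emph{On rigidity, limit sets, and end invariants of hyperbolic $3$-manifolds}, J. Amer. Math. Soc. \textbf{7} (1994).

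\bibitem[Mi2]{Mi2} Y. Minsky, \emph{Bounded geometry for Kleinian groups}, Invent. Math. \textbf{146} (2001).

\bibitem[Ra]{Ra} K. Rafi, \emph{A characterization of short curves of a Teichm\"uller geodesic}, Geom. Topol. \textbf{9} (2005).

\bibitem[Rai]{Rai} J. Raimbault, \emph{Exponential growth of torsion in abelian coverings}, Algebr. Geom. Topol. \textbf{12} (2012).

\bibitem[Ro]{Ro} T. Roblin, \emph{Ergodicit\'e et \'equidistribution en courbure n\'egative}, M\'em. Soc. Math. Fr. \textbf{95} (2003).

\bibitem[Sc]{Sc} J.-M. Schlenker, \emph{The renormalized volume and the volume of the convex core of quasifuchsian manifolds}, Math. Res. Lett. \textbf{20} (2013).

\bibitem[SW]{SW} D. Silver and S. Williams, \emph{Mahler measure, links and homology growth}, Topology \textbf{41} (2002).

\bibitem[TT]{TT} L. Takhtajan and L.-P. Teo, \emph{Liouville action and Weil--Petersson metric on deformation spaces, global Kleinian reciprocity and holography}, Comm. Math. Phys. \textbf{239} (2003).

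\bibitem[Tr]{Tr} R. Trevi\~no, \emph{On the non-uniform hyperbolicity of the Kontsevich--Zorich cocycle for quadratic differentials}, Geom. Dedicata \textbf{163} (2013).

\bibitem[Vi]{Vi} G. Viaggi, \emph{Volumes of random $3$-manifolds}, J. Topol. \textbf{14} (2021).

\bibitem[Wo]{Wo} S. Wolpert, \emph{Chern forms and the Riemann tensor for the moduli space of curves}, Invent. Math. \textbf{85} (1986).

\end{thebibliography}

\end{document}
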